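\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\widetilde{\mathcal R}}
\newcommand{\Prism}{\mathbf\Delta}
\newcommand{\Van}{\operatorname{Vect}^{\mathrm{an},\varphi}}
\newcommand{\Vphi}{\operatorname{Vect}^{\varphi}}
\newcommand{\Lcr}{\operatorname{Loc}^{\mathrm{crys}}_{\ZZ_p}}
\newcommand{\CHP}{\operatorname{Crys}^{\mathrm{HP}}}
\newcommand{\CF}{\operatorname{Crys}^{\mathrm{Fil}}}
\newcommand{\BdR}{\mathrm B^+_{\mathrm{dR}}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Fil}{Fil}
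\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Prismatic $F$-crystals on singular formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any $p$-adic formal scheme of finite type over $\cO_K$. We classify the analytic prismatic $F$-crystals on $X$ and show that their \'etale realizations are exactly the crystalline $\ZZ_p$-local systems. Full faithfulness, known for smooth $X$, can fail for normal $X$. In the colimit over formal models, it holds precisely when the generic fiber is reduced and the symbolic powers of its ideal are the ordinary powers. The main tool is a classification of Frobenius modules over an arbitrary bounded prism.
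\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complete discretely valued field $K$ of mixed characteristic $(0,p)$ with perfect residue field $k$. Fontaine defined crystalline representations of $G_K$ by means of the period ring $\mathrm B_\crys$. Bhatt--Scholze \cite{BS23} showed that the lattices in them are the prismatic $F$-crystals on $\Spf\cO_K$. Guo--Reinecke and, independently, Du--Liu--Moon--Shimizu extended this to smooth families.

\begin{theorem}[{\cite[Thm.~A]{GR24}, \cite{DLMS24}}]\label{GR}
If $X$ is smooth over $\cO_K$, then \'etale realization is an equivalence $T\colon\Van(X_\Prism)\to\Lcr(X_\eta)$.
\end{theorem}

There is now a logarithmic version for semistable $X$ \cite{DLMS}, and a version for $F$-gauges on smooth $X$ \cite{Pen25}. Guo--Yang \cite{GY24} defined crystalline local systems with respect to general models. For regular $p$-torsionfree $X$, Guo \cite{Guo26} proved that they come from reflexive prismatic $F$-crystals. All of these classification results concern regular formal schemes.

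In this article $X$ is an arbitrary $p$-adic formal scheme of finite type over $\cO_K$. It need not be flat, reduced or a local complete intersection, and $X_\eta$ may be singular. We compare prismatic $F$-crystals with two categories $\CHP(X)$ and $\CF(X)$, defined below. An object of either consists of a local system and an associated $F$-isocrystal, with a Hodge--Pink lattice in the first case and a Hodge filtration in the second.

\begin{maintheorem}\label{A}
For every $X$:
\begin{enumerate}[\upshape(i)]
\item there is an equivalence $\Van(X_\Prism)\simeq\CHP(X)$, natural in $X$;
\item the essential image of the \'etale realization $T$ is $\Lcr(X_\eta)$.
\end{enumerate}
\end{maintheorem}

Part (ii) follows from a comparison of lattices with filtrations.

\begin{maintheorem}\label{B}
For every $X$ there is a fully faithful functor $\cM\colon\CF(X)\to\Van(X_\Prism)$ with a canonical left inverse $\cD$. Both preserve the underlying local system.
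\begin{enumerate}[\upshape(i)]
\item There is an admissible blow-up $X'\to X$ such that, for all $M$, the crystals $M$ and $\cM\cD(M)$ are naturally isomorphic on $X'_\Prism$.
\item The functor $\cM$ is an equivalence under the following condition.
\begin{itemize}
\item[$(*)$] $X$ is covered by affine opens each of which is a local complete intersection, or has smooth generic fiber, or admits a $\delta$-structure.
\end{itemize}
\end{enumerate}
\end{maintheorem}

It remains to decide when the local system determines the crystal. Locally, write $X_\eta=V(J)$ inside a smooth rigid space. Let $X^\circ$ be the normalization of $X$ in $X_\eta$, and consider two conditions:
\begin{itemize}
\item[(N)] $X_\eta$ is reduced and each $J^n/J^{n+1}$ is torsionfree; that is, $J$ is radical and $J^n=J^{(n)}$ for all $n$;
\item[(H)] $X^\circ\to X$ is a universal homeomorphism.
\end{itemize}
Reduced local complete intersections satisfy (N), and normal flat $X$ satisfy (H).

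\begin{maintheorem}\label{C}
\begin{enumerate}[\upshape(i)]
\item If $T$ is fully faithful on every affine formal scheme \'etale over $X$, then \textup{(N)} and \textup{(H)} hold.
\item If \textup{(N)} and \textup{(H)} hold, then $\CF(X)\simeq\Lcr(X_\eta)$. If $(*)$ holds as well, then $T\colon\Van(X_\Prism)\to\Lcr(X_\eta)$ is an equivalence.
\item Let $X$ run through the formal models of any affinoid rigid space over $K$. Then
\[T\colon\colim_X\Van(X_\Prism)\longrightarrow\colim_X\Lcr(X_\eta)\]
is an equivalence if and only if \textup{(N)} holds.
\end{enumerate}
\end{maintheorem}

\begin{example}
Let $X$ be the formal scheme of $m\times n$ matrices of rank $\le1$ over $W(k)$. It is normal and flat, and $x_{ij}\mapsto x_{ij}^p$ defines a $\delta$-structure. For $m=2$, condition (N) holds \cite[Cor.~9.18]{BV88}, so Theorem~\ref{GR} is true for $X$. This $X$ is not a local complete intersection when $n\ge3$. For $m=n=3$ the determinant lies in $J^{(2)}$ but not in $J^2$, so Theorem~\ref{GR} is false for $X$.
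\end{example}

\begin{remark}
We do not know whether $(*)$ can be dropped from Theorem~\ref{B}(ii). Theorem~\ref{A}, Theorem~\ref{B}(i) and Theorem~\ref{C}(i),(iii) do not involve it.
\end{remark}

\subsection*{Dramatis personae}
For a bounded prism $(A,I)$, let $\Van(A)$ be the category of vector bundles $M$ on $\Spec A\smallsetminus V(p,I)$ with an isomorphism $\varphi_M\colon\varphi^*M[1/I]\simeq M[1/I]$. As in \cite[Def.~3.5]{GR24}, $\Van(X_\Prism)$ is the limit of these categories over all bounded prisms over $X$.

By an \emph{$F$-isocrystal} $E$ we mean a convergent $F$-isocrystal on $X_k$ over $W=W(k)$. It can be evaluated on $\mathrm A_\crys$ and on $\BdR(A)=A[1/p]^\wedge_I$ (Construction~\ref{eval}). If $\Spf(P/J)\subset X$ is open and $P$ is smooth over $W$, it also gives a module with connection over $\widehat P=P[1/p]^\wedge_J$.

\begin{definition}
A \emph{Hodge--Pink lattice} $\Xi$ in $E$ is a family of finite projective $\BdR(A)$-lattices $\Xi(A)\subset E(\BdR(A))[1/I]$, for $A\in X_\Prism$, compatible with base change.

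A \emph{Hodge filtration} on $E$ is locally a filtration $\Fil^n=\bigoplus_aJ^{n-a}E_a$ of $E(\widehat P)$, for some decomposition $E(\widehat P)=\bigoplus_aE_a$, such that $\nabla\Fil^n\subset\Fil^{n-1}\otimes\Omega^1_P$. Here $J^m$ is the unit ideal for $m\le0$. Given a lift $P\to A$ of the structure map, set
\[\Xi(\Fil)(A)=\sum_nI^{-n}\Fil^n\cdot\,\BdR(A).\]
\end{definition}

By Taylor's formula, the notion of Hodge filtration is independent of $P$, and $\Xi(\Fil)$ is independent of the lift. These definitions are modeled on \cite{GL12} and on Ogus's $T$-crystals \cite{Ogu94}.

\begin{definition}
An object of $\CHP(X)$ is a tuple $(L,E,\vartheta,\Xi)$. Here $L$ is a $\ZZ_p$-local system on $X_\eta$, $\Xi$ is a Hodge--Pink lattice in an $F$-isocrystal $E$, and $\vartheta\colon\BB_\crys(E)\simeq L\otimes\BB_\crys$ is a Frobenius equivariant isomorphism of pro-\'etale sheaves on $X_\eta$ which carries $\Xi(\mathbb A_{\inf})$ to $L\otimes\BB^+_\dR$. The category $\CF(X)$ is defined in the same way, with a Hodge filtration and its lattice $\Xi(\Fil)$. We call $L$ \emph{crystalline} if it underlies an object of $\CF(X)$.
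\end{definition}

For smooth $X$ this is Faltings's notion, as used in Theorem~\ref{GR}; see \cite[Def.~2.31, Prop.~2.33]{GR24}.

\subsection*{Strategy of the proof}
The proofs in \cite{BS23,GR24} use quasi-syntomic descent and the Beilinson fiber square. A general $X$ is not quasi-syntomic, so we work with one prism at a time. Theorem~\ref{prism} recovers an object of $\Van(A)$ from its restriction to $\{|I|\le|p|\ne0\}$ and a local system over the perfection of $A$. For the Breuil--Kisin prism and for $\mathrm A_{\inf}$, this goes back to Kisin \cite{Kis06} and Fargues \cite[Thm.~14.1.1]{SW20}. Our proof adapts the approximation and gluing methods of \cite{Ked08,KL15} to rings that are neither Hausdorff nor sheafy.

To study lattices we use rings of Witt vectors as prisms, in the spirit of the prismatization of Drinfeld and Bhatt--Lurie \cite{BL22}. They exhibit a Hodge--Pink lattice as an infinitesimally equivariant lattice on an open part of the deformation to the normal cone of $X_\eta$. Locally on $X_\eta$, this open part contains a translate of the vertex. There the lattice is graded, and so it comes from a filtration.

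\subsection*{Outline}
Section~\ref{s2} treats a single prism. Sections~\ref{s3}, \ref{s4} and \ref{s5} prove Theorems~\ref{A}(i), \ref{B} and \ref{C}, respectively.

\subsection*{Notation and conventions}
We use the foundations of \cite{BS22}. In a $\delta$-ring, $\varphi^j$ kills the $p^j$-torsion \cite[Lem.~2.28]{BS22}. The perfect prism of a perfectoid ring is $(\mathrm A_{\inf},\ker\theta)$, which differs from the normalization of \cite{GR24} by a Frobenius twist. The Witt vector Frobenius is $F$. We give $\ZZ_p[\![u]\!]$ the Frobenius $u\mapsto u^p$ and put $d=u-p$.

\section{Frobenius modules over a bounded prism}\label{s2}

Let $(A,(d))$ be a bounded prism over $\ZZ_p[\![u]\!]$. Every bounded prism has a flat cover of this form.

\subsection{Period rings}
Angle brackets denote $(p,u)$-completed polynomial rings. For integers $1\le a\le b$, put
\begin{gather*}
B_b^+=A\langle x\rangle/(px-u^b),\qquad C_a^+=A\langle y\rangle/(u^ay-p),\\
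\Lambda_{a,b}=A\langle x,y\rangle/(xy-u^{b-a})=xA\langle x\rangle\oplus A\langle y\rangle,\qquad D^+_{a,b}=\Lambda_{a,b}/(u^ay-p),
\end{gather*}
and $B_b=B_b^+[1/p]$, $C_a=C_a^+[1/u]$, $D_{a,b}=D_{a,b}^+[1/u]$. We do not take closures of ideals, so the integral rings are derived complete but may fail to be separated.

There are restriction maps which decrease $b$ and increase $a$. Frobenius extends, by $x\mapsto x$ and $y\mapsto y$, to maps which multiply the indices by $p$. The rings $B^+=B_1^+$ and $B=B_1$ depend only on the prism. The element $\varphi(d)$ is a unit in $B$. For $a>p$, the elements $d$ and $\varphi(d)$ are unit multiples of $u$ and $u^p$ in $C_a^+$.

\begin{lemma}\label{rings}
\begin{enumerate}[\upshape(i)]
\item The element $px-u^b$ is a nonzerodivisor in $A\langle x\rangle$. The element $d$ is a nonzerodivisor in $B_b$, and $(B_b)^\wedge_d=\BdR(A)$.
\item The sequence $A\to B_b^+\oplus C_a^+\to D_{a,b}^+$ is exact, and the kernel of the first map has square zero.
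\item Let $a\ge2$. Finite projective modules over $B_b[1/d]$ and $C_a$, together with an isomorphism over $D_{a,b}$, come from a finite projective $A[1/d]$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A translation of $x$ turns $px-u^b$ into $px-d^b$, whose constant term is a nonzerodivisor. The new $x$ is then a nonzerodivisor in $B_b^+$ with quotient $A/d^b$.

(ii) Put $\rho=u^ay-p$. Since $x\rho=u^b-px$, we have $\rho\Lambda_{a,b}=(px-u^b)A\langle x\rangle+\rho A\langle y\rangle$. Exactness follows from $A\langle x\rangle\cap A\langle y\rangle=A$. Let $\alpha,\beta$ lie in the kernel, and write $\alpha=\rho xg(x)=\rho h(y)$. As $\beta\in\rho\Lambda_{a,b}$, it kills $xg-h$. So it kills $h$, and hence $\alpha$.

(iii) By Whitehead's lemma we may present the modules by idempotent matrices $e_1,e_2$, and the isomorphism by a product $g$ of elementary matrices with $e_1g=ge_2$. The image of $B_b[1/d]$ is $u$-adically dense in $D_{a,b}$, because $u^{-1}=d^{-1}\sum(-p/d)^j$. After changing basis over $B_b[1/d]$, we may thus assume that $g=1+uw$ with $w$ a matrix over $\Lambda_{a,b}$.

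Successive approximation solves $\gamma+\eta=w-u\gamma\eta$ with $\gamma$ over $xA\langle x\rangle$ and $\eta$ over $A\langle y\rangle$. Then $g=(1+u\gamma)(1+u\eta)$, so further changes of basis give $g=1$. By (ii), $e_1$ and $e_2$ now come from a matrix over $A[1/d]$ which is idempotent modulo a square-zero ideal. Lift it to an idempotent.
\end{proof}

Let $\Vphi(B_b)$ be the category of finite projective $B_b$-modules $N$ with an isomorphism $\varphi_N\colon\varphi^*N[1/d]\simeq N[1/d]$.

\begin{lemma}\label{extend}
Restriction $\Vphi(B_{pb})\to\Vphi(B_b)$ is an equivalence. The functor $N\mapsto(\varphi^*N,N^\wedge_d)$ identifies $\Vphi(B)$ with the category of pairs $(E,\Xi)$, where $E$ is a finite projective $B$-module with $\varphi^*E\simeq E$ and $\Xi\subset E^\wedge_d[1/d]$ is a lattice.
\end{lemma}

\begin{proof}
Lemma~\ref{rings}(i) permits Beauville--Laszlo gluing along $d$. The inverse of the first functor pulls $N$ back along $\varphi\colon B_b\to B_{pb}$ and modifies the result by the lattice $N^\wedge_d$. The inverse of the second modifies $E$ by $\Xi$. This does not change $\varphi^*E$, since $\varphi(d)\in B^\times$.
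\end{proof}

Write $\wt A=W(H^+)$ for the perfection of $A$, and put $H=H^+[1/u]$. A tilde marks the rings formed from $\wt A$. The kernel and cokernel of $\wt A\to W(H^\circ)$ are killed by $u$. So $\wt C_a$ and $\wt D_{a,b}$ are the usual Banach rings of functions on the corresponding loci in $\Spa W(H^\circ)$. In particular $\wt C_a$ is closed in $\wt D_{a,a}$, since both carry the same Gauss norm.

The rings $\cR^{\rm int}=\colim_a\wt C_a$ and $\cR=\colim_a\lim_b\wt D_{a,b}$ are the extended Robba rings of $H$. By \cite[Thm.~8.5.3]{KL15}, $\varphi$-modules over $\cR^{\rm int}$ are equivalent to $\varphi$-modules over $W(H)$ and to $\ZZ_p$-local systems on $\Spa(H,H^\circ)$. By \cite[Thm.~6.3.12]{KL15}, $\varphi$-modules over $\cR$ are equivalent to vector bundles on the relative Fargues--Fontaine curve.

An \emph{\'etale lattice} for $N\in\Vphi(B)$ is a $\varphi$-module over $\cR^{\rm int}$ with an identification of its base change to $\cR$ with $N\otimes\cR$. The latter is defined by Lemma~\ref{extend}.

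\begin{theorem}\label{prism}
The functor $M\mapsto(M\otimes B,\,M\otimes\cR^{\rm int})$ is an equivalence from $\Van(A)$ to the category of objects of $\Vphi(B)$ equipped with an \'etale lattice.
\end{theorem}

\subsection{Full faithfulness}
For $M\in\Van(A)$, write $M[1/p]$ and $M^\circ$ for its sections over $\Spec A[1/p]$ and $\Spec A[1/d]$. The next lemma takes the place of the Beilinson fiber square in \cite[\S6.3]{BS23}.

\begin{lemma}\label{rational}
For $b>p$, the map $M[1/p]^{\varphi=1}\to(M\otimes B_b)^{\varphi=1}$ is bijective.
\end{lemma}

\begin{proof}
Let $Q$ be the kernel or the cokernel of $A\to B_b^+$. It is derived complete and has a semilinear $\varphi$. By Lemma~\ref{rings}(i), it is a cohomology group of
\[px-u^b\colon\Lambda_{b,b}/yA\langle y\rangle\longrightarrow\Lambda_{b,b}/A\langle y\rangle.\]
So $Q$ is a $C_b^+$-module, and $u$, $d$, $\varphi(d)$ act invertibly on $Q[1/p]$. It suffices to show that $1-\varphi$ is bijective on $M^\circ\otimes Q[1/p]$.

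Write $M^\circ$ as a summand of $A[1/d]^r$ and extend $\varphi_M$ by zero. On $Q[1/u]^r$ this gives an operator $u^{-h}G\varphi$, with $G$ a matrix over $C_b^+$. For $n\gg0$ put $\psi_n=u^{(p-1)n-h}G\varphi$, an endomorphism of $Q^r$, and let $K_n$ be the complex $1-\psi_n\colon Q^r\to Q^r$. Multiplication by $u$ is a map $K_{n+1}\to K_n$. It is a quasi-isomorphism, because the $\psi_n$ vanish on $Q[u]^r$ and on $(Q/u)^r$. Derived completeness gives $R\lim K_n=0$. Hence every $K_n$ is acyclic.

Since $p=u^by$, the map $u^n\colon Q^r\to Q[1/u]^r$ becomes bijective after inverting $p$. It intertwines $\psi_n$ with $u^{-h}G\varphi$, which proves the claim.
\end{proof}

\begin{lemma}\label{torsion}
The map $(M^\circ/p^n)^{\varphi=1}\to M\otimes W_n(H)$ is injective.
\end{lemma}

\begin{proof}
By induction, it suffices to treat an invariant $m\in p^jM^\circ/p^{j+1}M^\circ$ which vanishes over $H$. This module is $M^\circ\otimes A_j[1/u]$, where $A_j=A/(pA+A[p^j])$. The ring $A_j$ is a derived complete quotient of $A/p$ by a nil ideal.

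The coordinates of $m$ generate a finitely generated ideal $\mathfrak a\subset A_j[1/u]$, and $\mathfrak a\subset\mathfrak a^p$ because $m$ is invariant. So $\mathfrak a$ is generated by an idempotent $e$, which maps to $0$ in $H$. As $H^+$ is the completed perfection of $A_j$, the element $e=e^{p^i}$ lies in the image of $uA_j$ for large $i$. Thus $1-e$ is a unit and $e=0$.
\end{proof}

\begin{proof}[Proof of full faithfulness in Theorem~\ref{prism}]
Using internal Homs, we must show that compatible invariants of $M\otimes B$ and $M\otimes\cR^{\rm int}$ come from a unique invariant section of $M$. By Lemmas~\ref{extend} and \ref{rational}, the first comes from a unique $m\in M[1/p]^{\varphi=1}$. By compatibility, $m$ is integral in $M\otimes W(H)[1/p]$. Lemma~\ref{torsion} shows that its class in $M^\circ\otimes\QQ_p/\ZZ_p$ is zero.

So $m$ extends to a section of $M$, and the extensions form a torsor under $M^\circ[p^\infty]$. On this module $\varphi$ is locally nilpotent, so $1-\varphi$ is bijective. Hence exactly one extension is invariant.
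\end{proof}

\subsection{Essential surjectivity}
\begin{proof}[End of the proof of Theorem~\ref{prism}]
Let $N$ have an \'etale lattice, and extend $N$ to all $B_{p^n}$. For a large power $a$ of $p$, the lattice is given by a finite projective $\wt C_a$-module $\wt V$, an isomorphism $\wt\Phi\colon\varphi^*\wt V\simeq\wt V$ over $\wt C_{pa}$, and an isomorphism $\wt g\colon\wt V\simeq N$ over $\wt D_{a,pa}$. They satisfy $\varphi_N\varphi^*(\wt g)=\wt g\wt\Phi$ over $\wt D_{pa,pa}$.

\emph{Step 1: approximation.} Starting from each of $C_a^+$, $C_{pa}^+$, $D_{a,pa}^+$ and $D_{pa,pa}^+$, form the colimit along the Frobenius maps. These colimits are henselian along $u$, and they agree with the corresponding rings for $\wt A$ modulo all powers of $u$. After inverting $u$, they therefore map to the latter with dense image and carry the induced topology. By Hensel's lemma, an idempotent matrix over $\wt C_a$ is approximated by idempotent matrices over the colimit. So $\wt V$ descends to a finite projective module $V$.

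Choose generators $e_1,\dots,e_s$ of $\End(V)$. Over each of our rings, let $\mathfrak e$ denote the span of the $e_i$ with coefficients in the integral ring. After multiplying the $e_i$ by a large power of $u$, we have $e_ie_j\in u\mathfrak e$ and $\wt\Phi\varphi^*(e_i)\wt\Phi^{-1}\in u\mathfrak e$. Then $1+\mathfrak e$ is an open subgroup of the automorphism group. Close approximations $\Phi\in(1+\mathfrak e)\wt\Phi$ and $g\in\wt g(1+\mathfrak e)$ over the colimits are isomorphisms, and they satisfy
\begin{equation}\label{approx}
\Phi\varphi^*(e_i)\Phi^{-1}\in u\mathfrak e,\qquad g^{-1}\varphi_N\varphi^*(g)=(1+\epsilon)\Phi\quad\text{with }\epsilon\in\mathfrak e.
\end{equation}
All of this is defined at a finite stage, with index $b=p^na$ in place of $a$. There $\varphi_N$ identifies the pullback of $N$ with $N$ itself.

\emph{Step 2: correction.} We look for $\gamma=\sum\gamma_ie_i$ and $\eta=\sum\eta_ie_i$, with $\gamma_i\in xA\langle x\rangle$ and $\eta_i\in A\langle y\rangle$, such that over $D_{pb,pb}$
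\[\gamma+\eta=\epsilon+(1+\epsilon)\Phi\varphi^*(\gamma)\Phi^{-1}-\gamma\eta.\]
Expand the right side in the $e_i$, using \eqref{approx} and $e_ie_j\in u\mathfrak e$, and lift the finitely many coefficients to $\Lambda=\Lambda_{pb,pb}$. This gives an equation $w=w_0+u\Psi(w)$ for $w=(\gamma_i+\eta_i)\in\Lambda^s$, where $\Psi$ preserves congruences modulo each power of $(p,u)$. It has a solution because $\Lambda$ is complete and separated.

View the $\gamma_i$ in $B_{pb}^+$. Then $g'=g(1+\gamma)$ is an isomorphism over $D_{b,pb}$, $\Phi'=(1+\eta)\Phi$ is an isomorphism over $C_{pb}$, and $\varphi_N\varphi^*(g')=g'\Phi'$.

\emph{Step 3: gluing.} By Lemma~\ref{rings}(iii), $N[1/d]$ and $V$ glue along $g'$ to a finite projective $A[1/d]$-module. The lattice $N^\wedge_d$ extends it to a vector bundle $M$ on $\Spec A\smallsetminus V(p,d)$ with $M\otimes B_{pb}=N$. The maps $\varphi_N$ and $\Phi'$ agree over $D_{pb,pb}$. By Lemma~\ref{rings}(ii), they come from a map $\varphi_M\colon\varphi^*M[1/d]\to M[1/d]$. The same holds for their inverses. So $\varphi_M$ is invertible modulo a square-zero ideal, and hence invertible.

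\emph{Step 4: the lattice.} We return to $\wt A$ and the index $a$. The automorphism $h=\wt g^{-1}g'$ lies in $1+\mathfrak e$ and satisfies $h=\wt\Phi\varphi^*(h)\Phi'^{-1}$. Consider its class in
\[\End(\wt V)\otimes(\wt D_{a,pa}/\wt C_a)=\End(\wt V)\otimes(\wt D_{pa,pa}/\wt C_{pa}).\]
Both quotients of rings are $(\wt B^+_{pa}/\wt A)[1/u]$, and $\mathfrak e$ has the same image on both sides. If the class lies in $u^m\mathfrak e$, the equation shows that it lies in $u^{pm+1}\mathfrak e$. Since $\wt C_{pa}$ is closed in $\wt D_{pa,pa}$, the class is zero. The same applies to $h^{-1}$. So $h$ is defined over $\cR^{\rm int}$, and $M$ induces the given \'etale lattice.
\end{proof}

\section{Proof of Theorem~\ref{A}(i)}\label{s3}

A \emph{chart} is an open $\Spf R\subset X$ with a presentation $R=P/J$, where $P$ is a completed localization $W\langle x_1,\dots,x_n\rangle[1/g]^\wedge$ equipped with a Frobenius lift. It is \emph{toric} if the $x_i$ are units and $\varphi(x_i)=x_i^p$. Toric charts cover $X$.

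For now let $X=\Spf R$. A \emph{$P$-prism} is an $A\in X_\Prism$ which admits a map of prisms $h\colon(P[\![u]\!],d)\to(A,I)$ lifting the structure map. The $P$-prisms form a covering sieve, by \cite[Prop.~7.11]{BS22} applied to the perfection of $P[\![u]\!]$. Analytic $F$-crystals and Hodge--Pink lattices satisfy flat descent (\cite[proof of Lem.~3.6]{GR24}, \cite[Prop.~2.7]{BS23}). So they can be computed on this sieve.

\subsection{$F$-isocrystals}
\begin{construction}\label{eval}
Let $R'$ be a derived $p$-complete $W$-algebra with a map $R\to(R'/p)_{\rm red}$. A map $W[z_1,\dots,z_m]\to R'$ extends uniquely to the $p$-adic completion. So $R'$ is the filtered union of its subalgebras $S'$ that are topologically of finite type. For large $S'$, the torsionfree quotient $S$ of $S'$ is an enlargement of $X_k$ in the sense of \cite{Ogu84}. We put $E(R')=E(S)\otimes_SR'[1/p]$. This applies to $\mathrm A_\crys$ and to $B^+(A)$, and base change defines $\BB_\crys(E)$ and $E(\BdR(A))$.
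\end{construction}

\begin{proposition}\label{isoc}
The functor $E\mapsto(E(B^+(A)))_A$ is an equivalence from $F$-isocrystals to crystals $\cN$ of finite projective $B(A)$-modules on $P$-prisms with an isomorphism $\varphi^*\cN\simeq\cN$.
\end{proposition}

\begin{proof}
Let $S$ be $p$-torsionfree and $p$-complete. The map $F$ sends the kernel of $W(S)\to S/p$ into $pW(S)$. Given $R\to S/p$ and $j\ge1$, let $W(S)_j$ be the prism $(W(S),p)$ with the structure map induced by $F^j\colon S/p\to W(S)/p$. Then $F\colon W(S)_j\to W(S)_{j+1}$ is a map in $X_\Prism$.

Given $\cN$, put $E_j(S)=\cN(W(S)_j)\otimes_{W(S)}S$. This is an isocrystal on $p$-adic enlargements, its Frobenius pullback is $E_{j+1}$, and $\varphi_\cN$ gives $E_{j+1}\simeq E_j$. By Dwork's trick \cite[Prop.~2.18]{Ogu84}, $E_2$ is a convergent $F$-isocrystal. If $\cN$ comes from $E$, then $E_2$ is the second Frobenius pullback of $E$, so $E_2\simeq E$. It remains to construct a natural isomorphism
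\[\iota\colon\varphi^{2*}\cN(A)\simeq E_2(B^+(A)).\]

Since $B^+=B^+(A)$ may have unbounded torsion, we pass to a subprism of $A$. Fix $h\colon P[\![u]\!]\to A$. Choose $S'\subset B^+$ and $S$ as in Construction~\ref{eval}, with $S'$ containing $h(P)$ and $u/p$. Let $B'$ be the quotient of $B^+$ by the ideal generated by the torsion of $S'$. Then $B'$ is derived complete, $S\subset B'$ and $B'[1/p]=B$. Let $\rho\colon A\to W(B')$ be the $\delta$-map lifting $A\to B'$, and put
\[Q=\{a\in A: F^2\rho(a)\in W(S)\},\qquad \kappa=F^2\rho\colon Q\to W(S).\]
The map $\rho h$ factors through $W(S)$, and $F\rho(d)\in pW(S)^\times$. So $Q$ is a derived complete $\delta$-algebra over $P[\![u]\!]$. If $a\in A$ and $da\in Q$, then $pa\in Q$. Hence $(Q,d)$ is a bounded prism.

Suppose that $da\in h(P[\![u]\!])$ and that $a$ maps into $S'$. Then $F\rho(da)=F\rho(d)w$ for some $w\in W(S)$. The difference $F\rho(a)-w$ is killed by $p$, hence by $F$, and so $a\in Q$. For large $S'$ we apply this to $a=h(f)/d$, where $f$ runs through generators of $J$. We find that $Q$ is a $P$-prism over $X$, with maps
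\[A\longleftarrow Q\xrightarrow{\ \kappa\ }W(S)_2\]
in $X_\Prism$. The maps $B(Q)\to B(A)\xrightarrow{\varphi^2}B(A)$ and $B(Q)\to S[1/p]\to B(A)$ agree. The crystal property now gives $\iota$.

Enlarging $S'$ does not change $\iota$. Given a second map $h'$, the argument above applies to $(h'(x_i)-h(x_i))/d$ and to $(h'(d)/h(d))^{\pm1}$. So for large $S'$ the maps $h$ and $h'$ define the same object $Q\in X_\Prism$. Thus $\iota$ is canonical, and natural in $A$ and $\cN$. Finally $W(\varphi)\rho=\rho\varphi=F\rho$ as maps $A\to W(B^+)$. Hence $\varphi^*\iota_\cN=\iota_{\varphi^*\cN}$, and $\iota$ commutes with Frobenius.
\end{proof}

\subsection{The comparison isomorphism}
\begin{proof}[Proof of Theorem~\ref{A}(i)]
By Theorem~\ref{prism}, Lemma~\ref{extend} and Proposition~\ref{isoc}, an object of $\Van(X_\Prism)$ amounts to a pair $(E,\Xi)$ and compatible \'etale lattices for all $P$-prisms. Over each affinoid perfectoid mapping to $X_\eta$, the pair $(E,\Xi)$ defines a bundle $\mathcal V$ on the Fargues--Fontaine curve. It is the bundle of $E$, modified by $\Xi$ along the untilt. By $v$-descent, the \'etale lattices amount to a local system $L$ on $X_\eta$ and an isomorphism $\alpha\colon\mathcal V\simeq L\otimes\cO$. It suffices to give $\alpha$ on those affinoid perfectoids $\Spa(S,S^+)$ in the pro-\'etale site which lie over $\widehat{\overline K}$ and trivialize $L$.

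Given $\vartheta$, base change along $\mathrm A_\crys\to B^+(\mathrm A_{\inf})$ gives an isomorphism on the curve away from the untilt. It is meromorphic there and matches the lattices, so it defines $\alpha$.

Conversely, given $\alpha$, Theorem~\ref{prism} produces $M\in\Van(\mathrm A_{\inf}(S^+))$ with \'etale realization $L$. For such $M$ one has $M[1/\mu]=L\otimes\mathrm A_{\inf}[1/\mu]$, where $\mu=[\varepsilon]-1$. This is \cite[Lem.~3.13]{GR24}, whose proof involves only the perfectoid ring $S^+$. Pullback along $\varphi\colon\mathrm A_{\inf}\to\mathrm B_\crys$ gives $\vartheta$.

Both $\alpha$ and $\vartheta$ are determined by the isomorphism they induce over $\mathrm B_\dR$, so the two constructions are inverse to each other. The functor from tuples to crystals involves no choices. It therefore glues over a cover by charts and is natural in $X$.
\end{proof}

\section{Lattices and filtrations}\label{s4}

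Fix an $F$-isocrystal $E$, a chart, and generators $f=(f_1,\dots,f_r)$ of $J$. Let $\partial f$ be the Jacobian matrix and $P_\eta$ the generic fiber of $\Spf P$.

\subsection{Prisms of Witt vectors}
Let $S$ be $p$-torsionfree and $p$-complete, and let $x\colon P\to S$ satisfy $f(x)\in pS^r$. Let $Z(S,x)$ be the set of $z\in S^r$ such that
\[\Bigl(z,\ \frac{\varphi(f)(x)}{p^p-p},\ \frac{\varphi^2(f)(x)}{p^{p^2}-p},\ \dots\Bigr)\]
is the ghost vector of an element of $W(S)^r$. We use two standard facts.
\begin{enumerate}[(a)]
\item Every element of $\prod_{j\ge0}p^{j+1}S$ is a ghost vector.
\item If two maps from a $\delta$-ring to $S$ agree modulo $p^c$, with $c\ge1$, then their composites with $\varphi^j$ agree modulo $p^{c+j}$.
\end{enumerate}
They show that $Z(S,x)$ depends only on $x$ modulo $p^2$. It also does not change if we replace $p^{p^j}$ by $(p+t)^{p^j}$, for $t\in p^2S$. If it is nonempty, it is a coset of $G(S)^r$, where $G=\ker F=\mathbf G_a^\sharp$ \cite[\S3.4]{BL22}. Here $G(S)$ is an ideal of $S$ containing $p$. So $Z(S,x)$ is stable under adding elements of $pS^r$, and under forming $sz+(1-s)z'$ with $s\in S$.

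\begin{definition}
A \emph{test algebra} $(\cS,x,t)$ is a Banach $\QQ_p$-algebra $\cS$ with a map $x\colon P\to\cS$ and a nonzerodivisor $t$ generating a closed ideal. We require that $t\in p^2S$ and $f(x)/t\in Z(S,x)$ for some ring of definition $S\supset x(P)$.
\end{definition}

Any larger ring of definition has the same property.

\begin{lemma}\label{test}
Let $(\cS,x,t)$ be a test algebra.
\begin{enumerate}[\upshape(i)]
\item The $\delta$-map $P[\![u]\!]\to W(S)$ lifting $x$ and $u\mapsto p+t$ makes $W(S)$ a $P$-prism, with $\BdR(W(S))=\cS^\wedge_t$.
\item If $x'\equiv x$ and $t'\equiv t$ modulo $ptS$, then $(\cS,x',t')$ defines the same object of $X_\Prism$.
\item Let $A$ be any $P$-prism. For $c\gg0$, let $S_c$ be the $p$-adic completion of the subring of $\BdR(A)$ generated by $A$ and $\tau=d/p^c$. Then $S_c/\tau$ is $p$-torsionfree and $(S_c[1/p],h,d)$ is a test algebra. The map $A\to W(S_c)$ lies in $X_\Prism$ and induces an isomorphism on $\BdR$.
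\end{enumerate}
\end{lemma}

\begin{proof}
(i) The ghost components of $d$ are $t$ and unit multiples of $p$, so $d$ is a nonzerodivisor. Since $F(d)\in pW(S)^\times$, the ring $W(S)$ is $(p,d)$-complete, and the kernel of $W(S)/d\to S/t$ is killed by $p$. The ring $S/t$ has bounded torsion because $t\cS$ is closed. The condition on $f(x)/t$ says that $f\in dW(S)^r$.

(ii) By (a) and (b), the two $\delta$-maps $P[\![u]\!]\to W(S)$ agree modulo either image of $d$.

(iii) Let $p^c$ kill the $p$-power torsion of $A/d$. If $a\in A$ is torsion modulo $d$, then $p^ca\in dA$, so $a\in\tau A$ in $\BdR(A)$. Hence $\tau$ is a nonzerodivisor in $S_c$, and $S_c/\tau$ is the torsionfree quotient of $A/d$. The image of $h(f)/d$ in $W(S_c)^r$ gives the required element of $Z$.
\end{proof}

So a Hodge--Pink lattice has a value $\Xi(\cS,x,t)\subset E(\cS_t^\wedge)[1/t]$, compatible with maps of test algebras. In (ii), the two values correspond under the Taylor isomorphism. We call (iii) \emph{shrinking}; it also applies to a test algebra through $W(S)$. Two observations will be used repeatedly.

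First, equality of two lattices can be checked on a family of maps that is jointly injective modulo $t$. Indeed, such a family is jointly injective modulo every $t^n$.

Second, let $Y$ be a rational subdomain of a finite \'etale cover of $P_\eta$. If $x$ lifts to $Y$ modulo $t$, then $x$ lifts to $Y$ after shrinking. This is because units and idempotents lift once $t$ is small, and so do power-bounded elements. For the last point, let $a$ be power-bounded modulo $t$, and choose bounded $b_n\equiv a^n$ with $b_0=1$. Then $ab_n=b_{n+1}+tr_n$ with $r_n$ bounded. So $a^n=b_n+t\sum_{j<n}r_ja^{n-1-j}$ stays bounded when $t$ is small.

\subsection{Centers}
\begin{definition}
A \emph{center} is a rational subdomain $Y$ of a finite \'etale cover of $P_\eta$, together with $v\in\cO(Y)^n$, such that $\partial f\cdot v\in Z$ at every classical point of $Y_0=V(J)\subset Y$.
\end{definition}

\begin{lemma}\label{center}
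\begin{enumerate}[\upshape(i)]
\item For a center and $c\gg0$, we have $\partial f\cdot v\in Z(\cO(Y_c)^\circ)$, where $Y_c=\{|f|\le|p|^c\}\subset Y$.
\item For a toric chart, $X_\eta$ is covered by finitely many rational subdomains $U$ with the following property. There is a center $Y$, inside a finite \'etale cover of $P_\eta$, such that $Y_0$ contains an open and closed part $U'$ of the preimage of $U$ which surjects onto $U$. If $X_\eta$ is smooth, one can take $U=X_\eta$.
\item If $\varphi(J)\subset J$, then $(P_\eta,0)$ is a center.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a small polydisc $\mathbf D$, translation defines a flat map $Y_0\times\mathbf D\to Y$. Its image is open and contains $Y_0$, so it contains some $Y_c$. A small translation changes the coordinates and $\partial f\cdot v$ only modulo $p^2$. So the condition holds at all classical points of $Y_c$, which suffices.

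(ii) Let $P_m$ be obtained by adjoining $p^m$-th roots of $p$ and of the $x_i$. Let $X_m\subset P_{m,\eta}$ be the preimage of $X_\eta$, and let $\wt X\sim\lim X_m$ be the perfectoid limit. Teichm\"uller lifts give a map of prisms $P[\![u]\!]\to\mathrm A_{\inf}(\wt X)$. Then $\bar z=\theta(f/d)$ lies in $Z(\cO^+(\wt X))$.

Let $\xi\in\wt X$ be a point of rank one, with support $\mathfrak p\subset P[1/p]$. The map $g\mapsto\theta(g/d)(\xi)$ is a linear form on $\mathfrak p/\mathfrak p^2$. Since $V(\mathfrak p)$ is generically smooth, this form extends to $\Omega^1_P$. Thus $\bar z(\xi)$ lies in the image of $\partial f(\xi)$. For large $m$, we can therefore find a rational neighborhood $Y$ of the image of $\xi$ in the Berkovich space of $P_{m,\eta}$, and $v\in\cO(Y)^n$, with $|\bar z-\partial f\cdot v|\le|p|$ above $Y_0$. This is a center. As $X_m\to X_\eta$ is finite \'etale, a small neighborhood $U$ of the image of $\xi$ has the required property. Finitely many such $U$ cover, by compactness.

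If $X_\eta$ is smooth, the conormal sequence splits, so $\bar z=\partial f\cdot\wt v$ with $\wt v\in\cO(\wt X)^n$. Approximate $\wt v$ on $Y=P_{m,\eta}$.

(iii) All $\varphi^j(f)$ vanish on $X$, so $0\in Z$ there.
\end{proof}

\subsection{The filtration of a lattice}
For a center $(Y,v)$, put $E_Y=E(\widehat P)\otimes\cO(Y)^\wedge_J$.

\begin{proposition}\label{fil}
Let $\Xi$ be a Hodge--Pink lattice. There is a unique Hodge filtration on $E_Y$ whose lattice equals $\Xi$ on every test algebra equipped with a lift of $x$ to $Y$. It is functorial in $(E,\Xi)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a graded test algebra.} Let $\cS_Y$ be the affinoid algebra of the locus $|t|\le|p|^c$, $|f/t|\le|p|$ in the relative spectrum of $\cO(Y)[t,J/t]=\bigoplus_{n\in\ZZ}J^nt^{-n}$. It is reduced and $t$-torsionfree. Let $y\colon P\to\cS_Y$ be the tautological map, and put $x=y+tv$. For $c\gg0$ we have $f(x)/t\equiv\partial f\cdot v$ modulo $p\cS_Y^\circ$. So $(\cS_Y,x,t)$ is a test algebra, by Lemma~\ref{center}(i).

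By the Taylor isomorphism between $x$ and $y$, we view its lattice $\Xi_Y$ inside $E_Y\otimes(\cS_Y)^\wedge_t[1/t]$. For large $m$ it lies between $t^{m}E_Y$ and $t^{-m}E_Y$, extended to $(\cS_Y)^\wedge_t$. It thus gives a closed submodule of the completed direct sum
\[\widehat{\textstyle\bigoplus}_n\ t^{-n}\,J^{n-m}E_Y/J^{n+m}E_Y.\]

For $\lambda\in\ZZ_p^\times$ close to $1$, the automorphism $t\mapsto\lambda t$ changes $x$ and $t$ only modulo $pt$. By Lemma~\ref{test}(ii) it preserves $\Xi_Y$. So the submodule is stable under the degree operator. By Mahler's theorem it is stable under the projection onto the degrees in any class $n+p^j\ZZ$. Letting $j\to\infty$, we see that it is the completed sum of its homogeneous parts. Put
\[\Fil^n=E_Y\cap t^n\Xi_Y.\]
Any filtration as in the statement is given by this formula, which proves uniqueness and functoriality.

\emph{Step 2: this is a Hodge filtration.} The module $\Xi_Y/(t,f/t)\Xi_Y$ is graded and finite projective over $\cO(Y_0)$. Lift its part of degree $a$ to a finite projective $\cO(Y)^\wedge_J$-module $E_a$ with a map to $\Fil^a$. By the graded Nakayama lemma, the map $\bigoplus_at^{-a}E_a\otimes(\cS_Y)^\wedge_t\to\Xi_Y$ is surjective. It is then bijective, since the ranks agree. Taking homogeneous parts gives $\Fil^n=\bigoplus_aJ^{n-a}E_a$, and for $n\ll0$ this gives $E_Y=\bigoplus_aE_a$.

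For small $w\in\ZZ_p^n$, the automorphism $y\mapsto y+tw$ also preserves $\Xi_Y$, by Lemma~\ref{test}(ii). It sends $t^{-n}e$, for $e\in\Fil^n$, to $\sum_jt^{j-n}\nabla_w^je/j!$. The term with $j=1$ is a homogeneous part, so $\nabla_we\in\Fil^{n-1}$.

\emph{Step 3: other test algebras.} Let $(\cS,x,t)$ be a test algebra with a lift to $Y$. After shrinking, $t=p^{c'}\tau$ with $c'$ as large as we like, and $S/\tau$ is $p$-torsionfree. Put
\[\cS'=\cS\langle s,\tau'\rangle/(s\tau'-\tau),\qquad t'=p^{c'}\tau',\qquad x'=x+(1-s)t'v.\]
As $(\tau,p)$ is a regular sequence in $S$, the ring $\cS'$ is Banach, $t'$ is a nonzerodivisor, and $\cS'/t'=(\cS/t)\langle s\rangle$. In a ring of definition containing the image of $\cO(Y_c)^\circ$, we have
\[f(x')/t'\equiv s\,f(x)/t+(1-s)\,\partial f\cdot v\pmod p.\]
This lies in $Z$, so $(\cS',x',t')$ is a test algebra. It maps to $(\cS,x,t)$ by $s\mapsto1$. It also maps to $\cS''=\cS\langle s/p^b,\tau'\rangle/(s\tau'-\tau)$, injectively modulo $t'$. So it suffices to compare $\Xi$ and $\Xi(\Fil)$ on $\cS''$, for one large $b$.

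On $\cS''$ the vector $f(x)/t'=sf(x)/t$ is divisible by $p$. Hence $(y,t)\mapsto(x,t')$ defines a map of test algebras $\cS_Y\to(\cS'',x+t'v,t')$. Finally $x'\equiv x+t'v$ modulo $pt'$, so Lemma~\ref{test}(ii) finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{B} and Theorem~\ref{A}(ii)}
For a toric chart, the spaces $Y_0$ form an \'etale cover of $X_\eta$. By uniqueness, the filtrations of Proposition~\ref{fil} agree on fiber products of centers. They descend to a Hodge filtration $\Fil(\Xi)$. A test algebra for the product of two toric charts is a test algebra for each factor, with the same prism. So uniqueness also shows that $\Fil(\Xi)$ is independent of the chart and glues over $X$.

By construction, $\Fil(\Xi(\Fil))=\Fil$. By shrinking, $\Xi$ and $\Xi(\Fil(\Xi))$ agree on every $P$-prism $A$ such that $(A/I)[1/p]$ receives a continuous $R$-algebra map from some $\cO(Y_0)$. This includes $\mathrm A_{\inf}$ of a basis of the pro-\'etale site. Hence $\Xi\mapsto\Fil(\Xi)$ defines a functor $\CHP(X)\to\CF(X)$, left inverse to $\Fil\mapsto\Xi(\Fil)$. Both functors leave $(L,E,\vartheta)$ unchanged, so the latter is fully faithful. Together with Theorem~\ref{A}(i), this constructs $\cM$ and $\cD$, and it proves Theorem~\ref{A}(ii).

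The two lattices also agree on $A$ when $(A/I)[1/p]$ receives such a map from $\cO(U)$, with $U$ as in Lemma~\ref{center}(ii). Indeed, we may pass to a test algebra, base change to the finite \'etale cover, shrink, and take the direct factor given by $U'$. The resulting map is injective modulo $t$. Choose $X'$ so that the finitely many $U$ are generic fibers of opens of $X'$. This proves Theorem~\ref{B}(i). Taking $U=X_\eta$ proves Theorem~\ref{B}(ii) when $X_\eta$ is smooth. If $R$ has a $\delta$-structure, lift it to $P$ and use Lemma~\ref{center}(iii).

Finally, let $f$ be a regular sequence in a toric chart. By \cite[Ex.~7.9]{BS22}, the completed $\delta$-ring $A$ obtained from $P[\![u]\!]$ by freely adjoining $f/d$ is a bounded prism. It maps to every $P$-prism, and $A/d$ is topologically free over $R$ by the Hodge--Tate comparison. It suffices to show that the maps
\[(A/d)[1/p]\longrightarrow\cS_Y/t=\cO(Y_0)\langle f/pt\rangle\]
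are jointly injective as $Y$ runs through the centers. By topological freeness, this can be checked modulo the powers of the maximal ideals of $\cO(Y_0)$. By flatness, it is enough to treat the fiber at a classical point, with residue field $K'$.

The ring $A/d\,\widehat\otimes_R\cO_{K'}$ represents $Z$ on $p$-torsionfree $p$-complete $\cO_{K'}$-algebras. So it is the completed divided power polynomial ring in $f/d-\partial f\cdot v$. This ring injects into the ring of functions on any smaller polydisc, as required.\qed

\section{Proof of Theorem~\ref{C}}\label{s5}

\subsection{Sufficiency}
\begin{lemma}\label{N}
Under \textup{(N)}, the functor $(L,E,\vartheta,\Fil)\mapsto(L,E,\vartheta)$ is fully faithful.
\end{lemma}

\begin{proof}
A map of triples preserves the lattices at all classical points. So it preserves the filtrations on the fibers of $E$. On the smooth locus of $X_\eta$, a Hodge filtration is the filtered pullback of its reduction modulo $J$ along a local retraction. So the map preserves $\Fil$ there. By (N), $E(\widehat P)/\Fil^n$ is an iterated extension of torsionfree $\cO(X_\eta)$-modules. Hence the map preserves $\Fil$ everywhere.
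\end{proof}

\begin{lemma}\label{H}
If $X_\eta$ is reduced and \textup{(H)} holds, then $(L,E,\vartheta)\mapsto L$ is fully faithful.
\end{lemma}

\begin{proof}
A power of Frobenius factors through $X_k^\circ\to X_k$, so both schemes have the same $F$-isocrystals. We may thus assume that $X=X^\circ$ is affine. Using internal Homs, we must show that each section $\ell$ of $L[1/p]$ equals $\vartheta(\sigma)$ for a unique horizontal Frobenius invariant section $\sigma$ of $E$.

Let $z\in X_k$ be a closed point, $K_z=W(k(z))[1/p]$, and let $]z[\ \subset X_\eta$ be its tube. On the residue disc of $z$ in $P_\eta$, the isocrystal is constant, with fiber $E_z$. By \cite[Thm.~3.1]{Mar17}, the power-bounded functions on $]z[$ form the local ring $\widehat\cO_{X,z}$. So $]z[$ is nonempty, and the functions on it which are algebraic over $K_z$ form a totally ramified field extension $K'$.

These functions are also the global sections of $\BB_\dR$ on $]z[$. For smooth spaces this follows from \cite[Cors.~6.13, 6.19]{Sch13}, and both sides satisfy descent along resolutions of singularities. Thus over $]z[$, the section $\vartheta^{-1}(\ell)$ is an element $\sigma_z\in E_z\otimes K'$. At a classical point it is a Galois and Frobenius invariant element of $E_z\otimes\mathrm B_\crys$, so its coordinates are unramified over $K_z$. Therefore $\sigma_z\in E_z^{\varphi=1}$. The $\sigma_z$ determine $\sigma$, and it remains to see that they define an analytic section on the tube $]X_k[\ \subset P_\eta$.

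On a resolution $\pi\colon Y\to X_\eta$, the section $\vartheta^{-1}(\ell)$ is a horizontal section $s$ of $\pi^*E$. It agrees with $\sigma_z$ over each $]z[$. So its class in the coherent sheaf $\pi_*\pi^*E/E$ vanishes, and $s$ is defined on $X_\eta$.

For a polydisc $\mathbf D$ of radius less than $1$, consider the flat addition map $X_\eta\times\mathbf D\to\ ]X_k[$. As the radius tends to $1$, the open images of these maps cover $]X_k[$. Indeed, $X$ is flat, so every geometric point of $]X_k[$ has the same reduction as some point of $X_\eta$. The Taylor series of $s$ is an analytic section of the pullback of $E$ to $X_\eta\times\mathbf D$. Near each classical point it is the pullback of some $\sigma_z$. It therefore satisfies the descent condition, and flat descent gives $\sigma$.
\end{proof}

The two lemmas and Theorem~\ref{B}(ii) prove Theorem~\ref{C}(ii). For a reduced affinoid, the models with $X=X^\circ$ are cofinal. So Theorem~\ref{B}(i) gives the ``if'' part of Theorem~\ref{C}(iii).

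\subsection{Necessity}
Suppose that (N) fails on a chart. Let $J^{\langle n\rangle}\subset P[1/p]$ be the ideal of functions which vanish to order $n$ at every classical point of $X_\eta$. By the Zariski--Nagata theorem, there is a least $n\ge1$ for which some $g\in J^{\langle n\rangle}$ does not lie in $J^n$. The derivatives of $g$ lie in $J^{\langle n-1\rangle}=J^{n-1}$.

Let $E$ be the constant $F$-isocrystal with basis $e_0,e_n$ and $\varphi(e_i)=p^ie_i$. With its standard filtration, it is associated with $L=\ZZ_p\oplus\ZZ_p(-n)$. Define a second filtration by
\[\Fil'^{\,m}=J^me_0\oplus J^{m-n}(e_n+ge_0).\]
It is transversal because the derivatives of $g$ lie in $J^{n-1}$. It differs from the standard filtration because $g\notin J^n$.

At a geometric point over a classical point, $g$ maps into $(\ker\theta)^n\BdR$, so the two lattices agree there. By the maximum principle, they agree on every affinoid perfectoid in the pro-\'etale site. We obtain two objects of $\CF(X)$ with local system $L$. They are not isomorphic, on $X$ or on any blow-up, since every automorphism of $E$ preserves the two summands. By Theorem~\ref{B}, $T$ is not fully faithful. This completes the proof of Theorem~\ref{C}(iii).

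Now suppose that (N) holds and (H) fails. Then some geometric fiber of the finite map $X^\circ\to X$ is not a single point. So there is a connected affine $X_1$, \'etale over $X$, whose generic fiber is empty or disconnected. By Theorem~\ref{A}(i), the unit object of $\Van(X_{1,\Prism})$ has endomorphism ring $\QQ_p$ in the first case and $\ZZ_p$ in the second. The endomorphism ring of its \'etale realization is $0$ in the first case and has a nontrivial idempotent in the second. This proves Theorem~\ref{C}(i).\qed

\begin{thebibliography}{DLMS24}
\bibitem[BL22]{BL22} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
\bibitem[BS22]{BS22} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. 196 (2022).
\bibitem[BS23]{BS23} B.~Bhatt and P.~Scholze, \emph{Prismatic $F$-crystals and crystalline Galois representations}, Camb. J. Math. 11 (2023).
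\bibitem[BV88]{BV88} W.~Bruns and U.~Vetter, \emph{Determinantal rings}, Lecture Notes in Math. 1327, 1988.
\bibitem[DLMS24]{DLMS24} H.~Du, T.~Liu, Y.~S.~Moon and K.~Shimizu, \emph{Completed prismatic $F$-crystals and crystalline $\ZZ_p$-local systems}, Compos. Math. 160 (2024).
\bibitem[DLMS]{DLMS} H.~Du, T.~Liu, Y.~S.~Moon and K.~Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv:2404.19603.
\bibitem[GL12]{GL12} A.~Genestier and V.~Lafforgue, \emph{Structures de Hodge--Pink pour les $\varphi/\mathfrak S$-modules de Breuil et Kisin}, Compos. Math. 148 (2012).
\bibitem[GR24]{GR24} H.~Guo and E.~Reinecke, \emph{A prismatic approach to crystalline local systems}, Invent. Math. 236 (2024).
\bibitem[Guo26]{Guo26} H.~Guo, \emph{Ogus's conjecture on $F$-isocrystals}, arXiv:2606.22637.
\bibitem[GY24]{GY24} H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.
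\bibitem[Ked08]{Ked08} K.~S.~Kedlaya, \emph{Slope filtrations for relative Frobenius}, Ast\'erisque 319 (2008).
\bibitem[Kis06]{Kis06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253, 2006.
\bibitem[KL15]{KL15} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).
\bibitem[Mar17]{Mar17} F.~Martin, \emph{Analytic functions on tubes of non-archimedean analytic spaces}, with an appendix joint with C.~Kappen, Algebra Number Theory 11 (2017).
\bibitem[Ogu84]{Ogu84} A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology II}, Duke Math. J. 51 (1984).
\bibitem[Ogu94]{Ogu94} A.~Ogus, \emph{$F$-crystals, Griffiths transversality, and the Hodge decomposition}, Ast\'erisque 221 (1994).
\bibitem[Pen25]{Pen25} D.~Pentland, \emph{Syntomification and crystalline local systems}, arXiv:2510.16961.
\bibitem[Sch13]{Sch13} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).
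\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, 2020.
\end{thebibliography}

\end{document}
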